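# Confinement of Kinks in the Quantum Ising Chain

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider the ferromagnetic quantum Ising chain, at an arbitrary point of its ordered phase, in a weak longitudinal field $h$. We prove that the field breaks the two-kink continuum into bound states, as McCoy and Wu predicted. At each total momentum the spectrum below the four-kink threshold is discrete, and it agrees to within $o(h)$ with that of an explicit operator for a single droplet. The number of bound states grows like $1/h$. The lowest ones lie at distances of order $h^{2/3}$ above the two-kink threshold, with coefficients given by the zeros of the Airy function. Each of these produces a pole in the spin two-point function, whose weight we also find.

**Keywords:** Quantum Ising chain, kinks, droplet states, confinement, bound states.

**MSC numbers:** 82B10, 82B20, 81Q10

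## 1 Introduction

In the ordered phase of the Ising model a magnetic field binds kinks in pairs, because the droplet between two kinks costs an energy proportional to its length. In 1978 McCoy and Wu [MW] predicted, for the scaling limit of the planar model, that a weak field turns the two-particle cut of the spin correlation function into a sequence of poles located by the zeros of the Airy function. The prediction was refined in [FZ], worked out for the quantum chain in [R], and observed in CoNb$_2$O$_6$ [Co]. Its derivations rest on formal perturbation theory or on a truncation to two kinks. In this paper we prove it for the chain.

The Hamiltonian is
$$
H(h)=-\sum_{x\in\mathbb Z}\big(Z_xZ_{x+1}+gX_x+hZ_x\big),\qquad 0<g<1, \tag{1.1}
$$
where $X_x,Z_x$ are Pauli matrices. The value of $g$ is fixed throughout. At $h=0$ the model is solvable [Pf]. There are two translation invariant pure ground states, with magnetization $\pm\bar\sigma$, and the kinks are free fermions with dispersion $\varepsilon$ and mass $m$:
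$$
\bar\sigma=(1-g^2)^{1/8},\qquad \varepsilon(k)=2\sqrt{1+g^2-2g\cos k},\qquad m=\varepsilon(0)=2(1-g).
$$
The energies of two kinks with total momentum $P$ fill the range of
$$
\mathcal E_P(p)=\varepsilon(P/2+p)+\varepsilon(P/2-p).
$$
For $h>0$, a droplet of length $\ell$ should acquire the additional energy $f\ell$, where
$$
f=2\bar\sigma h .
$$

The field is an extensive perturbation. It destroys the solvability and changes the ground state, and the phase inside the droplet ceases to be a ground state at all. Moreover, the level spacing to be resolved vanishes with $h$.

The earlier rigorous results concern other regimes or other quantities. When $g$ is small compared with $h$, the lowest band can be constructed by expansions [Y], see also [DK]. For the classical model, Bricmont and Fröhlich [BF] analyzed the particle structure at low temperature, and Ott [O] proved Ornstein–Zernike decay at every fixed $h\neq0$. Ioffe, Ott, Shlosman and Velenik [IOSV] established Airy scaling for an interface that a weak field presses against a wall. None of these works determines the spectrum as $h\to0$. We know of no earlier proof of the asymptotics below, even for the lowest level and small $g$.

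### 1.1 Main Result

We will show that (1.1) has a unique translation invariant ground state $\omega_h$ for small $h>0$. On the orthogonal complement of the ground state vector, its GNS Hamiltonian $H_h$ is a direct integral of operators $H_h(P)$, $P\in(-\pi,\pi]$. We use the version with continuous matrix elements constructed in Section 5, which is defined for every $P$. Let $E_1(P)\le E_2(P)\le\cdots$ be the min-max values of $H_h(P)$.

We compare $H_h(P)$ with the *droplet operator*
$$
D(P)=\mathcal E_P(p)+f|\ell| \tag{1.2}
$$
on the odd functions of $\ell\in\mathbb Z$, where $p$ is the Fourier variable dual to $\ell$. We identify this space with $\ell^2(\{1,2,\dots\})$. The operator $D(P)$ has compact resolvent, and we denote its eigenvalues by $e_1(P)\le e_2(P)\le\cdots$.

**Theorem 1.1**

*a) There are $h_0>0$ and $C<\infty$ such that, for $0<h\le h_0$, the chain has exactly one translation invariant ground state. For every $P$ we have $H_h(P)\ge 2m-Ch$, and the spectral subspace of $H_h(P)$ below $4m-Ch$ is finite dimensional.*

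*b) Let $E<4m$. As $h\downarrow0$,*
$$
E_n(P)=e_n(P)+o(h),
$$
*uniformly in $P$ and in all $n$ with $\min\{E_n(P),e_n(P)\}\le E$.*

*c) For every $E<4m$ and every $P$,*
$$
\lim_{h\downarrow0}\ f\cdot\#\{n:E_n(P)\le E\}=\frac1{2\pi}\int_{-\pi}^{\pi}\big(E-\mathcal E_P(p)\big)_+\,dp .
$$

By c), the error in b) is smaller than the mean level spacing. The threshold $4m$ is the natural one, since a bound state of higher energy may be able to decay into two light ones.

For the second theorem, let $-z_1>-z_2>\cdots$ be the zeros of the Airy function. Define the dynamical structure factor $\mathcal S_h$ by
$$
\omega_h\big(Z_0Z_x(t)\big)-\omega_h(Z_0)^2=\int_{-\pi}^{\pi}\frac{dP}{2\pi}\int e^{i(Et-Px)}\,\mathcal S_h(P,dE).
$$

**Theorem 1.2** *There is $P_0>0$ such that the following hold for each fixed $n$, uniformly in $|P|\le P_0$, as $h\downarrow0$.*

*a) $E_n(P)$ is a simple eigenvalue, and*
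$$
E_n(P)=2\varepsilon(P/2)+z_n\big(\varepsilon''(P/2)f^2\big)^{1/3}+O(h^{4/3}).
$$

*b) The structure factor has an atom at $E_n(P)$ of weight*
$$
\mathcal S_h\big(P,\{E_n(P)\}\big)=\frac{4g^2\bar\sigma^2f}{\varepsilon''(P/2)\,\varepsilon(P/2)^4}+O(h^{7/6}).
$$

In particular, the masses are
$$
E_n(0)=4(1-g)+2z_n\Big(\frac{g\bar\sigma^2h^2}{1-g}\Big)^{1/3}+O(h^{4/3}),
$$
and to leading order their weights do not depend on $n$. Our constants depend on $g$, so we make no claim about the scaling limit $g\to1$, which was the setting of [MW].

The main idea comes from the work of Nachtergaele and Starr [NS] on droplets in the XXZ chain. They observed that a state of bounded energy is fully polarized on most intervals, and that at such an interval the Hamiltonian can be cut into a kink and an antikink Hamiltonian. We apply this to the effective perturbation produced by the field. On polarized intervals it acts only through the string tension $f$, and after cutting the droplet, its action on each wall vanishes by symmetry.

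To control the ground state we use the spectral flow of [HW, BMNS], together with the continuity argument for the gap from [BHM, MZ]. Local unitary transformations were applied to false vacua in [YL].

Section 2 recalls the solution at $h=0$, and Section 3 proves the estimate on polarized intervals. In Section 4 we construct $\omega_h$ and expand its Hamiltonian. Section 5 compares that Hamiltonian with (1.2), and Section 6 completes the proofs. Appendix A contains the locality estimates, and Appendix B the calculations for the droplet operator.

Constants $C,c>0$ may depend on $g$, and on $E,\delta,n$ where these occur. They never depend on $h$, $P$ or the volume.

## 2 Properties of the Ising Hamiltonians

Let $\mathcal A$ be the quasi-local algebra, $\Theta$ the global spin flip, and $\omega_\uparrow,\omega_\downarrow$ the two fully polarized product states. The GNS space $\mathcal H$ of $\omega_\uparrow$ has an orthonormal basis of configurations with finitely many down spins. We call their finite linear combinations *local vectors*, and write $\Omega$ for the all-up configuration.

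Let $n_x=(1-Z_x)/2$ and $N=\sum_xn_x$. Let $K$ count the kinks, that is, the bonds $b\in\mathbb Z+\frac12$ whose two spins differ. Then $K$ is even, $K\le2N$, and $K\ge2$ on $\Omega^\perp$.

We identify $\mathcal H$ with the even fermionic Fock space over the bonds. The configuration with kinks at $b_1<\dots<b_{2j}$ corresponds to $c^*_{b_1}\cdots c^*_{b_{2j}}\Omega$. For $a<b$, the operators $c_a^*c_b$, $c_b^*c_a$ and $c_a^*c_b^*$ are local spin operators. Each one tests the two bonds, flips the spins between them, and multiplies by the parity of the number of kinks strictly between them. In particular they are real and $\Theta$-invariant.

**Lemma 2.1** *There is an automorphism $\beta$ of $\mathcal A$ that commutes with translations, $\Theta$, the reflection $x\mapsto-x$ and complex conjugation, and that carries the dynamics of (1.1) into the dynamics $\tau^h$ of*
$$
T-h\sum_xS_x,\qquad S_x=\beta(Z_x),\qquad T=\sum_{a,b}t_{a-b}\,c_a^*c_b . \tag{2.1}
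$$
*Here $t_j$ are the Fourier coefficients of $\varepsilon$, and $S_x$ is exponentially localized at $x$. On $\mathcal H$ we have $[T,K]=0$ and $mK\le T\le CK$.*

**Proof:** Put $c_b^\pm=c_b^*\pm c_b$. Then $-Z_{b-1/2}Z_{b+1/2}=c_b^-c_b^+$ and $X_{b+1/2}=c_b^-c_{b+1}^+$. Hence $H(0)=\sum c_a^-M_{ab}c_b^+$, where $M$ has symbol $1-ge^{ik}$.

The polar decomposition is $M=|M|e^{\vartheta}$, where $\vartheta$ is real and antisymmetric, with $\vartheta_{a,a+j}=-g^j/(2j)$ for $j\ge1$. Define
$$
\Gamma=\tfrac14\sum_{a,b}\vartheta_{ab}\,(c_a^*c_b^*+c_ac_b).
$$
This is an antihermitian, exponentially decaying spin interaction with all the stated symmetries. Let $\beta=\exp[\Gamma,\cdot\,]$. The Lieb–Robinson bound shows that $S_x$ is exponentially localized.

We have $[\Gamma,c^\pm]=\mp\frac12\vartheta c^\pm$. So, on bilinears, $\beta$ replaces $c^\pm$ by $e^{\mp\vartheta/2}c^\pm$. It therefore maps $H(0)$ to $\sum c_a^-|M|_{ab}c_b^+$, which is $T$ up to a constant. ∎

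The state $\omega_\uparrow\circ\beta$ is the positively magnetized ground state at $h=0$. We use two known exact results about it. The first is the magnetization [Pf],
$$
\omega_\uparrow(S_x)=\bar\sigma. \tag{2.2}
$$
The second is the two-kink form factor [R, IST], needed only for Theorem 1.2 b). If $F_{ab}=\langle c_a^*c_b^*\Omega,S_0\Omega\rangle$, then
$$
\Big|\sum_{a<b}F_{ab}\big(e^{-i(k_1a+k_2b)}-e^{-i(k_2a+k_1b)}\big)\Big|
=\frac{\bar\sigma\,|\varepsilon(k_1)-\varepsilon(k_2)|}{2\,|\sin\frac{k_1+k_2}2|\sqrt{\varepsilon(k_1)\varepsilon(k_2)}}, \tag{2.3}
$$
with the right side extended by continuity.

## 3 Fully polarized intervals

Let $J_{x,r}=[x-r,x+r]$, and let $\mathbb E_{x,r}$ be the normalized partial trace onto the observables in $J_{x,r}$. Set
$$
\|A\|_{x,k}=\|A\|+\sup_{r\ge0}\,(1+r)^k\|A-\mathbb E_{x,r}A\| .
$$
A family $A_x$ is *almost local* if, for each $k$, the norms $\|A_x\|_{x,k}$ are bounded uniformly in $x$ and in all other parameters.

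The next lemma rests on the counting in Lemma 2.1 and Proposition 4.1 of [NS]: each kink prevents only $2r$ of the intervals $J_{x,r}$ from being fully polarized.

**Lemma 3.1** *Let $B_x=B_x^*$ satisfy $\|B_x\|_{x,3}\le\lambda$. The following bounds hold as forms on local vectors, for sums over any set of sites.*

*a) If $\omega_\uparrow(B_x^2)=0$ for all $x$, then $\pm\sum_xB_x\le C\lambda N$.*

*b) If $\omega_\uparrow(B_x^2)=\omega_\downarrow(B_x^2)=0$ for all $x$, then $\pm\sum_xB_x\le C\lambda K$.*

**Proof:** We start with b). Let $Q_{x,r}$ project onto the configurations that are not fully polarized in $J_{x,r}$. Then
$$
Q_{x,r-1}\le Q_{x,r},\qquad \sum_xQ_{x,r}\le2rK. \tag{3.1}
$$
Write $B'=\mathbb E_{x,r}B_x$. Since $B'$ is supported in $J_{x,r}$, its norm on the configurations that are all $\sigma$ in $J_{x,r}$ equals $\omega_\sigma(B'^2)^{1/2}$, for $\sigma=\uparrow,\downarrow$. By hypothesis this is at most $\|B_x-B'\|$. It follows that $B_x^{(r)}=Q_{x,r}B'Q_{x,r}$ satisfies
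$$
\|B_x-B_x^{(r)}\|\le5\|B_x-B'\| .
$$
Put $B_{x,r}=B_x^{(r)}-B_x^{(r-1)}$, with $B_x^{(-1)}=0$. Then $B_{x,r}$ is supported in $J_{x,r}$, and for every $k$
$$
B_x=\sum_{r\ge0}B_{x,r},\qquad B_{x,r}=Q_{x,r}B_{x,r}Q_{x,r},\qquad \|B_{x,r}\|\le C_k\|B_x\|_{x,k}(1+r)^{-k}. \tag{3.2}
$$
Thus $\pm B_{x,r}\le\|B_{x,r}\|Q_{x,r}$. Summing with (3.1) proves b).

For a), let $Q_{x,r}$ project onto the configurations with a down spin in $J_{x,r}$. Then $\sum_xQ_{x,r}\le(2r+1)N$, and the rest is unchanged. ∎

## 4 The ground state in a weak field

Fix an even real Schwartz function $w$ with $\int w=1$, whose Fourier transform vanishes outside $(-m,m)$. Put $W(t)=\operatorname{sgn}(t)\int_{|t|}^\infty w$. For $|h|\le1$ define
$$
G_x(h)=-\int W(t)\,\tau^h_t(S_x)\,dt,\qquad
\partial_h\alpha_h(A)=-i\,\alpha_h\Big(\Big[\sum_xG_x(h),A\Big]\Big),\quad\alpha_0=\mathrm{id},
$$
$$
A_x(h)=\alpha_h\Big(\int w(t)\,\tau_t^h(S_x)\,dt\Big),\qquad B_x(h)=\omega_\uparrow(A_x(h))-A_x(h).
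$$
These definitions make sense without any assumption of a gap. The spin flip sends $S_x$ to $-S_x$ and $\tau^h$ to $\tau^{-h}$. Hence $\Theta(G_x(h))=-G_x(-h)$ and $\Theta\alpha_h\Theta=\alpha_{-h}$, and so
$$
\Theta(A_x(h))=-A_x(-h). \tag{4.1}
$$

For a finite interval $\Lambda$, we *compress* an operator to $\Lambda$ by taking its partial expectation in the all-up state outside $\Lambda$. Let $T_\Lambda$ and $S_{x,\Lambda}$ be the compressions of $T$ and $S_x$, and put
$$
H_\Lambda(h)=T_\Lambda-h\sum_{x\in\Lambda}S_{x,\Lambda}.
$$
Using $H_\Lambda(h)$ and $S_{x,\Lambda}$, $x\in\Lambda$, in the definitions above, we obtain $\tau^{h,\Lambda}$, $G_{x,\Lambda}$, $\alpha_{h,\Lambda}$, $A_{x,\Lambda}$ and $B_{x,\Lambda}$. Let $d_x=\operatorname{dist}(x,\Lambda^c)$. The following standard facts are proved in Appendix A.

**Lemma 4.1**

*a) The families $A_x(h)$, $A_{x,\Lambda}(h)$ and $\alpha_h(S_x)$, and their first two derivatives in $h$, are almost local. The maps $\alpha_h^{\pm1}$ and $\tau_t^h$ preserve almost locality.*

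*b) For each $k$, $\|A_{x,\Lambda}(h)-A_x(h)\|\le C_k(1+d_x)^{-k}$. The same bound holds for $(\alpha_{h,\Lambda}^{\pm1}-\alpha_h^{\pm1})(A)$ and, at fixed $t$, for $(\tau_t^{h,\Lambda}-\tau^h_t)(A)$, if $A$ is almost local at $x$.*

Since $T\ge2m$ on $\Omega^\perp$, the choice of $w$ and (2.2) give $A_x(0)\Omega=\bar\sigma\Omega$. Define
$$
R_x=\bar\sigma Z_x-A_x(0),\qquad R=\sum_xR_x .
$$
Then $R_x\Omega=0$, and $R_x$ is odd under $\Theta$. So Lemma 3.1 b) applies, and
$$
B_x(0)=2\bar\sigma n_x+R_x,\qquad \pm R\le CK. \tag{4.2}
$$
The second bound also holds for partial sums of the $R_x$.

**Proposition 4.2** *There is $h_0>0$ such that, for $0\le h\le h_0$ and all $\Lambda$, we have $B_{x,\Lambda}(h)\Omega=0$ and*
$$
\widehat H_\Lambda(h):=T_\Lambda+\int_0^h\sum_{x\in\Lambda}B_{x,\Lambda}(h')\,dh'\ \ge\ (m-Ch)K+\tfrac12fN. \tag{4.3}
$$
*The operators $\widehat H_\Lambda(h)$ and $\alpha_{h,\Lambda}(H_\Lambda(h))$ differ by a constant.*

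**Proof:** As a distribution, $W'=\delta_0-w$. Integration by parts gives
$$
i[H_\Lambda(h),G_{x,\Lambda}(h)]=S_{x,\Lambda}-\int w(t)\,\tau_t^{h,\Lambda}(S_{x,\Lambda})\,dt .
$$
Hence $\partial_h\,\alpha_{h,\Lambda}(H_\Lambda(h))=-\sum_xA_{x,\Lambda}(h)$, which proves the last assertion.

At $h=0$, $\Omega$ is the unique ground state and the gap is at least $2m$. Let $[0,h_\Lambda]\subset[0,1]$ be the largest interval on which the ground state is simple with gap at least $m$. On this interval the choice of $w$ implies that each $A_{x,\Lambda}(h)$ commutes with the ground state projection of $\widehat H_\Lambda(h)$. So does $\partial_h\widehat H_\Lambda(h)$. By first order perturbation theory, that projection is constant. Therefore the ground state is $\Omega$, and $B_{x,\Lambda}(h)\Omega=0$.

For $h'\le h_\Lambda$, the differences $B_{x,\Lambda}(h')-B_{x,\Lambda}(0)$ annihilate $\Omega$ and are $O(h')$ in $\|\cdot\|_{x,3}$. By Lemma 3.1 a), their sum is at least $-Ch'N$.

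By Lemma 4.1 b), the sum $\sum_{x\in\Lambda}B_{x,\Lambda}(0)$ differs from the compression of $\sum_{x\in\Lambda}B_x(0)$ by an operator of norm at most $C$. This difference annihilates $\Omega$, so it is at least $-CK$. Together with (4.2), we find
$$
\widehat H_\Lambda(h)\ge(m-Ch)K+(f-Ch^2)N,\qquad 0\le h\le h_\Lambda .
$$
Choose $h_0<1$ with $Ch_0\le\min\{m/4,\bar\sigma\}$. Then (4.3) holds for $h\le\min\{h_0,h_\Lambda\}$, and the gap there is at least $3m/2$. The eigenvalues are continuous in $h$, so $h_\Lambda>h_0$. ∎

**Proposition 4.3** *Let $0<h\le h_0$. Then $\omega_h=\omega_\uparrow\circ\alpha_h\circ\beta$ is the unique translation invariant ground state of (1.1). Its GNS Hamiltonian $H_h$ acts in $\mathcal H$, the local vectors form a core for it, and on this core*
$$
(m-Ch)K+\tfrac12fN\le H_h\le CN, \tag{4.4}
$$
$$
\pm\big(H_h-T-fN-hR\big)\le Ch^2K+Ch^3N. \tag{4.5}
$$

**Proof:** By Lemma 4.1, the dynamics of $\widehat H_\Lambda(h)$ converges to $\widehat\tau_t=\alpha_h\tau_t^h\alpha_h^{-1}$ as $\Lambda\uparrow\mathbb Z$. The generators converge on almost local operators. Thus $\omega_\uparrow$ is a ground state for $\widehat\tau$, and $\omega_h$ is a ground state of (1.1). Also $B_x(h)\Omega=0$, and on local vectors
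$$
H_h=T+\int_0^h\sum_xB_x(h')\,dh' .
$$
The vectors $A\Omega$ with $A$ almost local lie in the domain of $H_h$ and are invariant under $e^{itH_h}$. They therefore form a core. Since $\mathbb E_{0,r}A\,\Omega\to A\Omega$ in the graph norm, so do the local vectors. The lower bound in (4.4) is the limit of (4.3), and the upper bound follows from Lemma 3.1 a).

Next, write
$$
B_x(h')=B_x(0)+h'B_x'(0)+B_x^{\rm rem}(h').
$$
All three terms annihilate $\Omega$, and $\|B_x^{\rm rem}(h')\|_{x,3}\le Ch'^2$. By (4.1), $B_x'(0)$ is $\Theta$-invariant, so it annihilates the all-down state too. Apply Lemma 3.1 b) to $B_x'(0)$ and Lemma 3.1 a) to the remainder. With (4.2), this gives (4.5).

Finally, let $\nu$ be a translation invariant ground state for $\tau^h$. Such a state minimizes the mean energy [BR, Theorem 6.2.58], so
$$
\nu(H_\Lambda(h))-\inf\operatorname{spec}H_\Lambda(h)=o(|\Lambda|).
$$
By (4.3), the left side is at least $\frac f2\sum_{x\in\Lambda}\nu(\alpha_{h,\Lambda}^{-1}(n_x))$. Dividing by $|\Lambda|$ and using Lemma 4.1 b), we obtain $\nu(\alpha_h^{-1}(n_x))=0$ for all $x$. Hence $\nu\circ\alpha_h^{-1}=\omega_\uparrow$. ∎

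## 5 Evaluation of $H_h$ on droplet states

Let $\Pi$ be the projection onto $K=2$. Its range is spanned by the droplets $|a,b\rangle=c_a^*c_b^*\Omega$, $a<b$, and on these $N=b-a$ is the length.

The bound (4.2) would locate the eigenvalues only to within $O(h)$, which is the level spacing. We improve it by cutting the droplet in its polarized interior.

**Proposition 5.1** *On the range of $\Pi$ we have $\pm\Pi R\Pi\le CN^{-2}$.*

**Proof:** Decompose $R_x=\sum_rR_{x,r}$ as in (3.2), and put $R^{(r)}=\sum_xR_{x,r}$. The operator $R_x$ is real, because $w$ is even. It is odd under $\Theta$, and covariant under translations and reflection. The partial traces and the projections $Q_{x,r}$ respect these symmetries. So $R^{(r)}$ is real, symmetric, $\Theta$-odd, and invariant under translations and reflection.

Suppose $b-a>2r$. The term $R_{x,r}$ annihilates $|a,b\rangle$ unless $J_{x,r}$ contains one of the two kinks, and it cannot contain both. If it contains $a$, then the first spin to its left is up and the first spin to its right is down. A two-kink outcome then consists of a displacement of $a$. Its amplitude is the same as on an infinite chain with the single kink $\uparrow\downarrow$. The same reasoning applies at $b$. Therefore
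$$
\Pi R^{(r)}|a,b\rangle=\sum_ju(j)\,|a+j,b\rangle+\sum_jv(j)\,|a,b+j\rangle,
$$
where $u(j)$ and $v(j)$ are the amplitudes with which $R^{(r)}$ displaces an isolated kink $\uparrow\downarrow$, respectively $\downarrow\uparrow$, by $j$.

The spin flip gives $v(j)=-u(j)$. The reflection gives $v(j)=u(-j)$. Since $R^{(r)}$ is real, symmetric and translation invariant, $u(-j)=u(j)$. Hence $u=v=0$.

It follows that $\Pi R^{(r)}\Pi$ is supported on droplets of length at most $2r$. By (3.1), its norm is at most $4r\|R_{0,r}\|$. Thus
$$
\pm\Pi R\Pi\le\sum_r4r\|R_{0,r}\|\,\mathbb 1_{N\le2r}\le16\,N^{-2}\sum_rr^3\|R_{0,r}\|,
$$
and the last sum converges by (3.2). ∎

We now fix the total momentum. A *shape* $s$ is a class of configurations other than $\Omega$ modulo translations. For a configuration $\xi$, let $\operatorname{mid}(\xi)$ be the midpoint of its first and last down spins. The map
$$
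\widehat\psi(P,s)=\sum_{\xi\in s}e^{-iP\operatorname{mid}(\xi)}\psi(\xi)
$$
is unitary from $\Omega^\perp$ onto $L^2\big((-\pi,\pi],\frac{dP}{2\pi};\ell^2(\text{shapes})\big)$. At most $2r+1$ translates of a shape fit into $J_{0,r}$. Expanding $A$ in the differences $(\mathbb E_{0,r}-\mathbb E_{0,r-1})A$, we see that $\widehat{A\Omega}(P)$ is continuous in $P$ and
$$
\|\widehat{A\Omega}(P)\|\le C\|A\|_{0,2}. \tag{5.1}
$$

The operator $H_h$ maps each configuration to a vector $A\Omega$ with $A$ almost local. So its matrix elements between shapes are continuous in $P$. They define a quadratic form on finitely supported vectors for every $P$. Translation invariant inequalities, such as (4.4) and (4.5), hold for almost every $P$, and then by continuity for all $P$.

By (4.4), the form is closable, and its closure has the form domain of $N$. This defines $H_h(P)$. The direct integral of these operators is $H_h$ restricted to $\Omega^\perp$, since the two forms agree on a common core.

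The two-kink shapes are labeled by their length $\ell\ge1$. Applying $T$ to the antisymmetric wave function $e^{iP(a+b)/2}u(b-a)$ shows that, on these shapes, the fiber of $T+fN$ is $D(P)$.

**Proposition 5.2** *For each $\delta>0$ there is a constant $C$ such that, for small $h$ and all $P$,*
$$
\Pi H_h(P)\Pi\le D^+(P),\qquad H_h(P)\ge D^-(P)\oplus(4m-\delta),
$$
*where the direct sum refers to $\Pi$ and $1-\Pi$, and*
$$
D^\pm(P)=(1\pm Ch^2)D(P)\pm Ch\,N^{-2}.
$$

**Proof:** We have $D(P)\ge2m+fN$. So on the range of $\Pi$, the right side of (4.5) is at most $Ch^2D(P)$. With Proposition 5.1 this gives the upper bound.

For the lower bound, write $\psi=\phi+\chi$ with $\phi=\Pi\psi$, so that $K\ge4$ on $\chi$. The operators $T$, $N$ and $K$ commute with $\Pi$. In the lower bound given by (4.5), the only cross term therefore comes from $hR$. By (4.2),
$$
2h|\langle\phi,R\chi\rangle|\le Ch\,\|\phi\|\,\|K^{1/2}\chi\|\le C'h^2\|\phi\|^2+\tfrac\delta8\langle\chi,K\chi\rangle .
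$$
The terms in $\phi$ are bounded below by $\langle\phi,D^-(P)\phi\rangle$, after increasing $C$. The terms in $\chi$ are bounded below by the expectation of
$$
(m-\tfrac\delta8-Ch)K+(f-Ch^3)N,
$$
which is at least $(4m-\delta)\|\chi\|^2$ for small $h$. ∎

## 6 Completion of the proofs

**Proof of Theorem 1.1:** Uniqueness is part of Proposition 4.3. The lower bound in (4.4) is diagonal in the shapes and is at least $2(m-Ch)$. It is below $4(m-Ch)$ only on finitely many two-kink shapes. The min-max principle now gives a).

For b), choose $\delta$ with $E<4m-2\delta$, and let $e_n^\pm(P)$ be the eigenvalues of $D^\pm(P)$. Proposition 5.2 gives
$$
\min\{e_n^-(P),4m-\delta\}\le E_n(P)\le e_n^+(P). \tag{6.1}
$$
If $e_n(P)>5m$, then $e_n^-(P)>4m$ for small $h$, and so $E_n(P)>E$. We may thus assume $e_n(P)\le5m$.

The $n$th eigenvalue of $D(P)+\lambda N^{-2}$ is piecewise analytic in $\lambda$. Its derivative is $\langle u,N^{-2}u\rangle$ for a unit eigenvector $u$. By Lemma B.1, this is uniformly $o(1)$ for $|\lambda|\le Ch$. Hence $e_n^\pm(P)=e_n(P)+o(h)$ uniformly, and (6.1) proves b).

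Part c) follows from b) and Lemma B.2, because the limit is continuous in $E$. ∎

For Theorem 1.2, put
$$
\mu=\varepsilon''(P/2),\qquad \kappa=(f/\mu)^{1/3},\qquad \widetilde D=D(P)-2\varepsilon(P/2),\qquad\widetilde H=H_h(P)-2\varepsilon(P/2).
$$
The even function $\mathcal E_0=2\varepsilon$ has a unique, nondegenerate minimum at $p=0$. We can therefore choose $P_0>0$ so that, for $|P|\le P_0$,
$$
2\varepsilon(P/2)\le3m,\qquad\mu\ge c,\qquad\mathcal E_P(p)-\mathcal E_P(0)\ge c\,(1-\cos p). \tag{6.2}
$$
Note that $\kappa$ is of order $h^{1/3}$.

**Proof of Theorem 1.2:** By (6.2) and the discrete Hardy inequality, $N^{-2}\le C\widetilde D$. Also $\widetilde D\ge f$. Proposition 5.2, with $\delta=m/2$, thus gives
$$
\Pi\widetilde H\Pi\le(1+Ch)\widetilde D,\qquad\widetilde H\ge(1-Ch)\widetilde D\oplus\tfrac m2 . \tag{6.3}
$$
By Lemma B.3 and the min-max principle, the $j$th eigenvalue of $\widetilde H$ is
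$$
\lambda_j=\mu\kappa^2z_j+O(\kappa^4)
$$
for each fixed $j$. The $z_j$ are distinct, so a) follows.

For b), let $\psi_j$ be the unit eigenvectors of $\widetilde H$, and let $\phi_j$ be the unit vectors of Lemma B.3. By (6.3) and that lemma,
$$
\langle\phi_j,\widetilde H\phi_j\rangle=\lambda_j+O(\kappa^4),\qquad\langle\phi_i,\phi_j\rangle=O(\kappa)\quad(i\ne j).
$$
We claim that, for suitable phases, $v_n=\psi_n-\phi_n$ satisfies
$$
\|v_n\|=O(\kappa),\qquad\langle v_n,\widetilde Hv_n\rangle=O(\kappa^4). \tag{6.4}
$$

Assume this for all smaller indices. Write $\phi_n=\sum_{j\le n}b_j\psi_j+\chi$, with $\chi\perp\psi_1,\dots,\psi_n$ and $b_n\ge0$. Then $b_j=O(\kappa)$ for $j<n$. Evaluating $\widetilde H-\lambda_n$ in $\phi_n$ gives
$$
\langle\chi,(\widetilde H-\lambda_n)\chi\rangle=O(\kappa^4).
$$
On the complement of $\psi_1,\dots,\psi_n$ we have $\widetilde H\ge\lambda_{n+1}\ge(1+c)\lambda_n$. Hence $\langle\chi,\widetilde H\chi\rangle=O(\kappa^4)$, $\|\chi\|=O(\kappa)$ and $b_n=1-O(\kappa^2)$. This proves (6.4).

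The measure $\mathcal S_h(P,\cdot)$ is the spectral measure of $H_h(P)$ in the vector $\Phi_h$, the fiber at $P$ of $\alpha_h(S_0)\Omega$. By (5.1) and Lemma 4.1, $\|\Phi_h-\Phi_0\|=O(h)$. The two-kink component of $\Phi_0$ is
$$
F_P(\ell)=\sum_{b-a=\ell}e^{-iP(a+b)/2}F_{ab},
$$
and it decays exponentially in $\ell$. So Hardy's inequality, (6.3) and (6.4) yield
$$
|\langle\Phi_0,v_n\rangle|^2\le C\big(\|N^{-1}\Pi v_n\|^2+\|(1-\Pi)v_n\|^2\big)\le C\langle v_n,\widetilde Hv_n\rangle=O(\kappa^4).
$$
Lemma B.3 gives $\phi_n(\ell)=\kappa^{3/2}\ell+O(\kappa^{5/2}\ell^2)$. Combining these estimates,
$$
|\langle\Phi_h,\psi_n\rangle|=\kappa^{3/2}\Big|\sum_{\ell\ge1}\ell F_P(\ell)\Big|+O(\kappa^2). \tag{6.5}
$$

With $k_{1,2}=P/2\pm p$, the left side of (2.3) is $2\,|\sum_\ell F_P(\ell)\sin p\ell|$. Divide by $|p|$, let $p\to0$, and use $\varepsilon(k)\varepsilon'(k)=4g\sin k$. The result is
$$
\Big|\sum_{\ell\ge1}\ell F_P(\ell)\Big|=\frac{2g\bar\sigma}{\varepsilon(P/2)^2}.
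$$
Squaring (6.5) and inserting $\kappa^3=f/\mu$ proves b). ∎

## Appendix A

Here we prove Lemma 4.1. We use the following forms of the Lieb–Robinson bound [NSY], which hold uniformly in the volume. Let $A$ be supported in $J_{x,r}$.

If the local terms of the generator are exponentially localized, then
$$
\|\tau_t(A)-\mathbb E_{x,r+j}\tau_t(A)\|\le C(1+r)\|A\|\,e^{C|t|-cj}.
$$
If the local terms are almost local, possibly time dependent, and the time is at most one, then the flow and its inverse satisfy the same bound with $C_k(1+j)^{-k}$ in place of the exponential, for every $k$.

Expand a general $A$ in the differences $(\mathbb E_{x,r}-\mathbb E_{x,r-1})A$. For each $k$ we obtain $k'$ such that
$$
\|\tau^h_t(A)\|_{x,k}\le C_k(1+|t|)^{k'}\|A\|_{x,k'},\qquad\|\alpha_h^{\pm1}(A)\|_{x,k}\le C_k\|A\|_{x,k'}. \tag{A.1}
$$
The first bound, together with the rapid decay of $w$ and $W$, shows that $G_x(h)$ is almost local, as the second bound requires.

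If $\Psi_y$ is almost local, the same expansion gives
$$
\Big\|\sum_y[\Psi_y,A]\Big\|_{x,k}\le C_k\|A\|_{x,k'}, \tag{A.2}
$$
because only terms with overlapping supports contribute.

Derivatives in $h$ are given by the equation for $\alpha_h$ and by
$$
\partial_h\tau_t^h(A)=-i\int_0^t\tau_s^h\Big(\Big[\sum_yS_y,\tau^h_{t-s}(A)\Big]\Big)ds .
$$
Each derivative is thus a finite composition of the operations in (A.1) and (A.2), with polynomial growth in $t$. That growth is absorbed by $w$ and $W$. The finite volume estimates are identical, and a) follows.

For b), the infinite and finite volume Hamiltonians differ by $\sum_y\Psi_y$, where $\Psi_y$ is almost local and $\|\Psi_y\|\le C_k(1+d_y)^{-k}$. Apply Duhamel's formula to the two dynamics. The terms with $|y-x|\le d_x/2$ are small in norm. The remaining terms have small commutators with the evolved operator, by (A.1). This bounds the difference by $C_k(1+|t|)^{k'}(1+d_x)^{-k}$.

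Integrating against $W$ gives $\|G_{y,\Lambda}-G_y\|\le C_k(1+d_y)^{-k}$, where $G_{y,\Lambda}=0$ for $y\notin\Lambda$. The same Duhamel argument now applies to the flows $\alpha_{h,\Lambda}^{\pm1}$ and $\alpha_h^{\pm1}$. Combining the two comparisons gives the bound for $A_{x,\Lambda}-A_x$. ∎

## Appendix B

This appendix concerns only the operator (1.2). On its space, $N$ is multiplication by $\ell\ge1$.

**Lemma B.1** *Fix $C_0$ and $E_0$. As $h\downarrow0$, $\langle u,N^{-2}u\rangle\to0$ uniformly over $P$, over $|\lambda|\le C_0h$, and over unit eigenvectors $u$ of $D(P)+\lambda N^{-2}$ with eigenvalue at most $E_0$.*

**Proof:** Suppose not. Along a sequence $h\to0$, we may assume that the momenta converge to some $P\in[-\pi,\pi]$, the eigenvalues converge to $E$, and the eigenvectors converge weakly to $u$. Since $N^{-2}$ is compact, $u\ne0$. Testing the eigenvalue equation against basis vectors gives $\mathcal E_P(p)u=Eu$.

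The function $\mathcal E_P$ is real analytic, so it must then be constant. This is false for $P=0$. It is also false for $P\neq0$, because the two summands of $\mathcal E_P$ have different complex branch points. ∎

**Lemma B.2** *For all $E$ and $P$, $\ f\cdot\#\{n:e_n(P)\le E\}\to\frac1{2\pi}\int_{-\pi}^\pi(E-\mathcal E_P(p))_+\,dp$ as $h\downarrow0$.*

**Proof:** The claimed limit is continuous under uniform changes of $\mathcal E_P$. By the min-max principle we may therefore assume that $\mathcal E_P$ is an even trigonometric polynomial, so that $D(P)$ is banded.

Decouple the region $\ell>C/f$, which for large $C$ has no spectrum below $E+1$. Cut the rest into blocks of length $\lceil f^{-1/2}\rceil$ with periodic boundary conditions. These changes have rank $O(f^{-1/2})$. Replace $f\ell$ by a constant on each block, which is a change of norm $O(f^{1/2})$.

The blocks are now diagonalized by plane waves. The count, multiplied by $f$, is a Riemann sum for $(2\pi)^{-1}$ times the area of $\{(y,p):y\ge0,\ \mathcal E_P(p)+y\le E\}$. ∎

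**Lemma B.3** *Assume (6.2). For fixed $n$, the $n$th eigenvalue of $\widetilde D$ is $\mu\kappa^2z_n+O(\kappa^4)$. There are unit vectors $\phi_n$ with*
$$
\|(\widetilde D-\mu\kappa^2z_n)\phi_n\|=O(\kappa^4),\qquad\langle\phi_j,\phi_n\rangle=O(\kappa)\ \ (j\neq n),\qquad\phi_n(\ell)=\kappa^{3/2}\ell+O(\kappa^{5/2}\ell^2).
$$
*All estimates are uniform in $|P|\le P_0$.*

**Proof:** The functions $a_n(y)=\mathrm{Ai}(y-z_n)/\mathrm{Ai}'(-z_n)$ are orthonormal on $(0,\infty)$. They satisfy $a_n(0)=0$ and $a_n'(0)=1$. Extend them to odd functions, so that $-a_n''+|y|a_n=z_na_n$ on $\mathbb R$. This equation shows that $a_n$ is $C^3$, with a fourth derivative that is bounded and decays exponentially.

Let $\phi_n$ be the normalization of $\kappa^{1/2}a_n(\kappa\ell)$. By Riemann sums, the normalizing factor is $1+O(\kappa)$ and the mutual inner products are $O(\kappa)$. Taylor's formula at $0$ gives the last estimate of the lemma.

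The Fourier coefficients $\gamma_j$ of $\mathcal E_P$ are even in $j$, decay exponentially, and satisfy $\frac12\sum_j j^2\gamma_j=-\mu$. Taylor's formula to fourth order gives
$$
\sum_j\gamma_j\big(a_n(\kappa\ell+\kappa j)-a_n(\kappa\ell)\big)=-\mu\kappa^2a_n''(\kappa\ell)+O\big(\kappa^4e^{-\kappa|\ell|}\big).
$$
Since $f|\ell|=\mu\kappa^2|\kappa\ell|$, the first estimate follows. In particular, $\widetilde D$ has an eigenvalue within $O(\kappa^4)$ of each $\mu\kappa^2z_j$, $j\le n$.

It remains to exclude other low eigenvalues. Take any sequence $h\to0$, $|P|\le P_0$, and unit vectors $u$ with $\langle u,\widetilde Du\rangle\le C\kappa^2$. Let $v$ be the piecewise linear function with $v(\kappa\ell)=\kappa^{-1/2}u(\ell)$. By (6.2), the integral $\int_0^\infty(|v'|^2+y|v|^2)$ stays bounded. A subsequence therefore converges in $L^2$ to some $v_\infty\in H_0^1(0,\infty)$, and inner products are preserved in the limit.

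The rescaled Fourier series of $u$ converge in $L^2$ to the Fourier transform of the odd extension of $v_\infty$. Moreover,
$$
\frac{\mathcal E_P(\kappa k)-\mathcal E_P(0)}{\mu\kappa^2}\to k^2
$$
for every $k$. Fatou's lemma yields
$$
\int_0^\infty\big(|v_\infty'|^2+y|v_\infty|^2\big)\,dy\le\liminf\frac{\langle u,\widetilde Du\rangle}{\mu\kappa^2}.
$$
Apply this to the span of the first $n+1$ eigenvectors. The min-max principle for the Airy operator shows that the $(n+1)$st eigenvalue of $\widetilde D$ is at least $\mu\kappa^2(z_{n+1}-o(1))$. The $n$ eigenvalues found above are therefore the lowest $n$. ∎
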